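\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}_p}
\newcommand{\Fl}{{\mathbb F}_{\ell}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\PSPACE}{{\sf PSPACE}}
\newcommand{\GapP}{{\sf GapP}}
\newcommand{\SP}{\#{\sf P}}

\begin{document}

\title[The dimension problem for $S_n$ in characteristic $p$]{Simple modules for $S_n$ in characteristic $p$: the dimension problem is PSPACE-complete.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that computing the dimension of the simple $\F S_n$-module $D(\lambda)$ from $p$ and the Young diagram of $\lambda$ is $\PSPACE$-complete, already for $n\le p^{1+\varepsilon}$. It follows that $\dim D(\lambda)$ has no combinatorial expression, with or without signs, unless ${\sf P}^{\SP}=\PSPACE$.
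\end{abstract}

\section{Introduction.}
Let $\lambda$ be a partition of $n$ and let $p$ be a prime. The dimension of the Specht module $S(\lambda)$ is given by the hook formula. If $\lambda$ is $p$-regular, the reduction of $S(\lambda)$ modulo $p$ has a simple head $D(\lambda)$, and every simple $\F S_n$-module arises exactly once in this way, see [J]. To find $\dim D(\lambda)$ is one of the oldest open problems of the subject. There are answers for special shapes, for instance in [E2] and [Ma], and for three rows there is a partial conjectural picture in [LW, Je]. In [RH], Ryom-Hansen realized the simple modules as the modules generated by rescaled Jucys-Murphy idempotents, and proposed this as a route to a combinatorial expression for $\dim D(\lambda)$. We show here that, under a standard hypothesis of complexity theory, no such expression exists.

\medskip
Such a statement needs a definition. Following [P], a positive combinatorial expression is taken to be a function in $\SP$, that is, a count of objects of polynomial size that can be recognized in polynomial time. We allow signs as well. The differences of two functions in $\SP$ form the class $\GapP$, which is closed under sums with exponentially many terms and products with polynomially many factors, see [FFK]. It contains every signed count of tableaux, paths or fillings of the usual kind, and in particular the ordinary characters of $S_n$.

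\medskip
Our main result, Theorem \ref{main}, says that the function
$$ (p,\lambda)\longmapsto \dim D(\lambda) $$
is $\PSPACE$-complete. Any question that can be decided in polynomial space can be answered in polynomial time from the dimensions of two simple modules. For any fixed $\varepsilon>0$ these can be chosen with $n\le p^{1+\varepsilon}$ and with at most $p^{\varepsilon}$ rows. Hence, if $\dim D(\lambda)$ were in $\GapP$, then $\PSPACE$ and the whole counting hierarchy would collapse to ${\sf P}^{\SP}$. The prime $p$ is part of the input throughout. We do not prove the corresponding statement for one fixed prime.

\medskip
The closest earlier work is due to Williamson. In [W1, W2] he showed that certain numbers from Schubert calculus occur as $1\times1$ intersection forms of Bott-Samelson varieties, and used this to disprove the conjecture of James; see [Sp] for a small counterexample. This rules out one particular formula, whereas we are concerned with all formulas. We take from [W2] the idea of producing an intersection form as an Euler class on a smooth fibre. We also rely on the tilting character formula of Riche and Williamson [RW1] and on a gadget from Valiant's work [V] on the permanent. In characteristic zero, Ikenmeyer, Pak and Panova [IPP] proved that the squares of the characters of $S_n$ are not in $\SP$ unless the polynomial hierarchy collapses, but these squares do lie in $\GapP$. We know of no earlier hardness result for $\dim D(\lambda)$.

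\medskip
The special difficulty of the problem is that $\dim D(\lambda)$ is a single number. It is the sum, over exponentially many tableau classes, of the ranks of the blocks of a Gram matrix. A hard computation placed in one block is therefore buried under all the others, and the hardness of finer invariants would say nothing about the sum. We get around this by means of a second prime $\ell$. To a partition that carries the computation we attach many short rows. These rows do not affect the relevant decomposition numbers, but they give complete control of the $\ell$-adic sizes of the Specht modules involved. The leading $\ell$-adic digit of $\dim D(\lambda)$ then becomes the value of an immanant, attached to the $p$-canonical basis, at a matrix of our choice.

\medskip
The paper is organized as follows. Section 2 collects the known results that we use. Section 3 expresses immanants in terms of dimensions. In section 4 we attach to a graph a rank over $\F$ and express it as an immanant. In section 5 we choose the graph so that this rank is the sum of the ranks of all flattenings of a given tensor. In section 6 we encode a space-bounded computation in such a tensor and prove the main result.

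\section{Basic notation and the $p$-canonical basis.}
From now on $p$ is odd. Permutations act on the right and $s_j:=(j,j+1)$. If $\lambda$ is a partition of $n$ with at most $M$ parts, its $\beta$-numbers are $\beta_i:=\lambda_i+M-i$ for $1\le i\le M$, and we have
\begin{equation}\label{hook}
\dim S(\lambda)=n!\,\frac{\prod_{i<j}(\beta_i-\beta_j)}{\prod_i\beta_i!}.
\end{equation}

Let $W$ be either $S_N$ or the affine Weyl group of $GL_M$. On the corresponding complex flag variety, or affine flag variety, let $\E_w$ be the indecomposable parity sheaf with coefficients in $\F$ attached to $w\in W$, see [JMW]. Let $h_{u,w}$ be the total dimension of its stalk on the cell of $u$. The elements
$$ c_w:=\sum_u h_{u,w}\,u $$
form a basis of $\Z W$, unitriangular for the Bruhat order. This is the $p$-canonical basis, specialized at $1$. We write $\theta_x(\xi)$ for the coefficient of $c_x$ in $\xi\in\Z W$, and we extend $\theta_x$ to other coefficient rings by linearity.

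\medskip
Suppose that $3\le M<p$ and that $W$ is the affine Weyl group. It acts on ${\mathbb R}^M$ from the left, as the group generated by the reflections in the hyperplanes $t_a-t_b\in p\Z$. Fix $\beta^0\in\Z^M$ in the fundamental alcove $t_1>\dots>t_M>t_1-p$. When $w\beta^0$ is decreasing, let $T(w)$ and $\nabla(w)$ be the indecomposable tilting module and the dual Weyl module for $GL_M$ whose highest weight has $\beta$-numbers $w\beta^0$. By [RW1], see also [RW2], we have
\begin{equation}\label{RW}
(T(w):\nabla(u))=\sum_{\sigma\in S_M}\sgn(\sigma)\,h_{\sigma u,w}.
\end{equation}
Let $V$ be the natural module. A partition $\lambda$ of $n$ with at most $M$ parts is $p$-regular, and by [D, E1] the tilting module of highest weight $\lambda$ occurs in $V^{\otimes n}$ with multiplicity $\dim D(\lambda)$.

\begin{lemma}\label{dimension}
Let $\lambda$ be a partition of $n$ with $\beta$-numbers $w\beta^0$. Then
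$$ \dim D(\lambda)=\sum_{\mu}\theta_w(u_\mu)\dim S(\mu), $$
where $\mu$ runs over the partitions $\mu\unrhd\lambda$ of $n$ whose $\beta$-numbers have the form $u_\mu\beta^0$.
\end{lemma}
\begin{proof}
Map the identity $u=\sum_{w'}\theta_{w'}(u)c_{w'}$ to $\sgn\otimes_{\Z S_M}\Z W$. If $w'\beta^0$ is not decreasing, then $sc_{w'}=c_{w'}$ for some simple reflection $s\in S_M$, so $c_{w'}$ maps to zero. By (\ref{RW}), the coefficient of $[T(w)]$ in the class of $\nabla(u)$ is therefore $\theta_w(u)$. The dual Weyl module of highest weight $\mu$ occurs $\dim S(\mu)$ times in a good filtration of $V^{\otimes n}$. By linkage and triangularity it contributes to $[T(w)]$ only for the stated $\mu$.
\end{proof}

\begin{lemma}\label{parabolic}
Let $S_N$ be a standard parabolic subgroup of the affine Weyl group, and let $z$ be minimal in $zS_N$. Then $\theta_{zx}(zw)=\theta_x(w)$ for $x,w\in S_N$, where the right hand side is formed in $S_N$.
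\end{lemma}
\begin{proof}
The union of the cells indexed by $zS_N$ is open in its closure. It is isomorphic, compatibly with the cells, to the product of an affine space and the flag variety of $GL_N$. The restriction of $\E_{zw}$ to it is indecomposable by [JMW, Proposition 2.11], so $h_{zu,zw}=h_{u,w}$. Since $zS_N$ is convex in the Bruhat order, the inverse matrices agree as well.
\end{proof}

We next recall how $\theta_x$ is computed for $S_N$. Let $E_w$ be the coordinate flag in $\C^N$ whose $j$'th basis vector is $e_i$, where $iw=j$. For $I\subseteq\{1,\dots,N-1\}$ let $b_I\in\Z S_N$ be the sum of the elements of $\langle s_i\mid i\in I\rangle$. Given $I_1,\dots,I_r$, let $\BS$ be the smooth projective variety of sequences of flags that start at $E_1$ and whose $t$'th step changes only subspaces with dimension in $I_t$. Let $\pi$ send a sequence to its last flag. The fibres of $\pi$ are connected, see [BrKu, Chapter 3]. The opposite Schubert cell $\mathcal S$ through $E_x$ is a normal slice to the cell of $x$, and $\pi^{-1}(\mathcal S)$ is smooth.

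\begin{lemma}\label{euler}
Let $F:=\pi^{-1}(E_x)$. If $F$ is empty, then $\theta_x(b_{I_1}\cdots b_{I_r})=0$. If $F$ is smooth, then $\theta_x(b_{I_1}\cdots b_{I_r})$ is the rank of multiplication on $H^*(F,\F)$ by the Euler class of the normal bundle of $F$ in $\pi^{-1}(\mathcal S)$.
\end{lemma}
\begin{proof}
The complex $R\pi_*\F$ is a direct sum of shifts of the $\E_w$, and the total dimensions of its stalks are the coefficients of $b_{I_1}\cdots b_{I_r}$. So we must count the summands that are shifts of $\E_x$. By [JMW, section 3] their number is the rank of the intersection form, that is, of the map
$$ H^*(\pi^{-1}(\mathcal S),\pi^{-1}(\mathcal S)\setminus F)\longrightarrow H^*(F). $$
For smooth $F$, the Thom isomorphism turns this map into multiplication by the Euler class, as in [W2].
\end{proof}

\section{Dimensions and immanants.}
For an $N\times N$ matrix $A$ over a commutative ring and $x\in S_N$ we define
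$$ \per(A):=\sum_{w\in S_N}\Big(\prod_i A_{i,iw}\Big)\,w,\qquad \Imm_x(A):=\theta_x(\per(A)). $$
Thus $\per(A)$ belongs to the group algebra, and $\Imm_x$ is the analogue for the $p$-canonical basis of the Kazhdan-Lusztig immanants of [RS]. Let $\ell$ be a prime, let $v_\ell$ be the $\ell$-adic valuation and let $\Z_{(\ell)}$ be the localization of $\Z$ at $\ell$. The following Theorem says that every value of an immanant can be read off from the dimension of one simple module.

\begin{Thm}\label{extract}
Let $N\ge8$, and let $p$ and $\ell$ be primes with $N^{16}\le p\le 2^N$ and $N^2<\ell<2N^2$. Let $x\in S_N$ and let $A$ be an $N\times N$ matrix over $\Fl$. In time polynomial in $p$ one can compute a partition $\lambda$ of some $n\le pN^2$, with at most $N^5$ parts, and a nonzero rational number $C$, such that $\dim D(\lambda)/C$ lies in $\Z_{(\ell)}$ and reduces to $\Imm_x(A)$ modulo $\ell$.
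\end{Thm}
\begin{proof}
Set $H:=N(N-1)/2$ and $K:=N^2$, and set $r_j:=K\ell^4+\ell j$ for $1\le j\le N$. Then $r_j\le17N^{10}<p$. Consider the set
$$ \G:=\{\,ph+r_j\mid 0\le h\le H,\ 1\le j\le N\,\}. $$
We call $h$ the height of $ph+r_j$. The difference of two distinct elements of $\G$ has valuation $1$ if their heights agree and valuation $0$ otherwise. Define $a:\G\to\Fl$ by $a(p(N-i)+r_j):=A_{ij}$ for $1\le i\le N$, and by zero at the other heights.

\medskip
We first construct a set $\Sigma$ of $K|\G|$ integers in $[0,K\ell^4)$, and integers $\kappa,\kappa_0$, such that for every $b\in\G$ of height $h$
\begin{equation}\label{prescribe}
\ell^{\,\kappa h-\kappa_0}\,g(b)\equiv a(b)\mod \ell\Z_{(\ell)},\qquad\mbox{where } g(b):=\frac{1}{b!}\prod_{s\in\Sigma}(b-s).
\end{equation}
Put $\kappa:=\lfloor p/(\ell-1)\rfloor$ and $\nu(b):=v_\ell(b!)-\kappa h$. We have $v_\ell(b!)=(b-d(b))/(\ell-1)$, where $d(b)$ is the sum of the digits of $b$ in base $\ell$. Since $b<p^2\le4^N$, there are at most $2N$ digits. It follows that $\nu(b)-K\ell^4/(\ell-1)$ lies in $[-2N,H+2N]$. As $H+4N<K$, the minimum $\nu_0$ of $\nu$ on $\G$ satisfies $0\le\nu(b)-\nu_0<K$.

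The set $\Sigma$ will consist of $K$ numbers $s_{b,1},\dots,s_{b,K}$ for each $b\in\G$, with $v_\ell(b-s_{b,t})\in\{2,3\}$. Numbers that belong to different $b$ are then incongruent modulo $\ell^2$. For $b'\ne b$ the quotient $(b-s_{b',t})/(b-b')$ is congruent to $1$ modulo $\ell$. Hence, up to a factor congruent to $1$,
$$ g(b)=\frac{1}{b!}\prod_{b'\ne b}(b-b')^K\,\prod_{t}(b-s_{b,t}). $$
The first product has valuation $K(N-1)$. By choosing the classes of the $s_{b,t}$ modulo $\ell^4$, we can give the second product any valuation in $[2K,3K]$ and any nonzero leading digit. Each class has $K$ representatives in $[0,K\ell^4)$, so the $s_{b,t}$ can be taken distinct. If $a(b)\ne0$ we choose the valuation $2K+\nu(b)-\nu_0$ and adjust the leading digit. If $a(b)=0$ we choose the valuation one larger. This gives (\ref{prescribe}) with $\kappa_0:=K(N+1)-\nu_0$.

\medskip
Let $M:=N+|\Sigma|$, so that $M\le N^5<p$. For $w\in S_N$ let $\lambda(w)$ be the partition whose $\beta$-numbers are
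$$ p(N-i)+r_{iw}\quad(1\le i\le N), $$
followed by the elements of $\Sigma$. We take $\lambda:=\lambda(x)$. Its size $n$ is at most $pH+17N^{15}\le pN^2$.

The $\beta$-numbers of $\lambda(w)$ are pairwise incongruent modulo $p$, and $r_j,r_{j+1}$ are consecutive among their residues. Interchanging $r_j$ and $r_{j+1}$ is therefore the reflection in a wall of the alcove, and the type of this wall depends only on $j$. For $w=1$ the wall is $t_j-t_{j+1}=p$, and the $\beta$-numbers lie on the same side of it as the fundamental alcove. Thus $\lambda(w)$ has $\beta$-numbers $zw\beta^0$ for a suitable $\beta^0$, with $z$ as in Lemma \ref{parabolic}. In the formula of Lemma \ref{dimension}, the coefficient of $\dim S(\lambda(w))$ is consequently $\theta_x(w)$.

Now let $\mu$ be any partition that occurs in that formula. Its $\beta$-numbers are nonnegative and have the same residues modulo $p$ as those of $\lambda$. Since $\mu\unrhd\lambda$, the smallest $|\Sigma|$ of them have sum at most $\sum_{s\in\Sigma}s$. But $\Sigma$ consists of the $|\Sigma|$ smallest residues, so these $\beta$-numbers are exactly the elements of $\Sigma$. The others, say $b_1>\dots>b_N$, have residues $r_1,\dots,r_N$ in some order, and their heights add up to $H$. In particular they belong to $\G$. By (\ref{hook}),
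$$ \dim S(\mu)=C_0\prod_{i<j}(b_i-b_j)\prod_i g(b_i),\qquad C_0:=n!\,\frac{\prod_{s>s'}(s-s')}{\prod_s s!}, $$
where $s,s'$ run over $\Sigma$. Put
$$ C:=C_0\,\ell^{\,N\kappa_0-\kappa H}\prod_{1\le i<j\le N}p(j-i). $$
By (\ref{prescribe}) we have $\dim S(\mu)/C\in\Z_{(\ell)}$. If two of the $b_i$ have the same height, this number is divisible by $\ell$. Otherwise the heights are $N-1,\dots,1,0$, so that $\mu=\lambda(w)$ for some $w$. Then $b_i-b_j\equiv p(j-i)$ modulo $\ell$, and $\dim S(\mu)/C$ reduces to $\prod_iA_{i,iw}$. Lemma \ref{dimension} now gives the congruence. All the computations involve polynomially many integers with polynomially many digits.
\end{proof}

\section{Graphs and Bott-Samelson varieties.}
In this section a graph $\Gamma$ is finite, may have multiple edges but no loops, and carries a capacity $k_v\in\{1,2,3\}$ at each vertex $v$. We define
$$ \mathcal A_\Gamma:=\F[\,y_v\,]/(y_v^{k_v+1}),\qquad f_\Gamma:=\prod_{\text{edges }uv}(y_u+y_v), $$
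and we let $\rho(\Gamma)$ be the rank of multiplication by $f_\Gamma$ on $\mathcal A_\Gamma$. Let $\Gamma'$ be obtained from $\Gamma$ by inserting two vertices of capacity $1$ on every edge. Our aim is to express $\rho(\Gamma')$ as an immanant.

\medskip
Decompose $\C^N$ into \emph{blocks}, each spanned by consecutive basis vectors. Given an ordering of the blocks and a complete flag $\phi_U$ in each block $U$, concatenation gives a flag in $\C^N$, which we call \emph{split}. A \emph{schedule} is a sequence of events, starting from the standard ordering. Each event involves two blocks that are adjacent in the current ordering. It is either a \emph{crossing}, which interchanges them, or a \emph{contact}, which leaves the ordering unchanged. We require that \emph{no pair of blocks takes part in more than one event}.

A schedule determines $x\in S_N$: the flag $E_x$ is the split flag for the final ordering that has the opposite coordinate flag in every block. To a crossing we attach the permutation that interchanges the two groups of positions and keeps the order within each. To a contact we attach $1+s_i$, where $i$ and $i+1$ are the positions at which the two blocks meet. For each block $U$, choose subsets $I_U,I'_U$ of $\{1,\dots,\dim U-1\}$. Let
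\begin{equation}\label{xi}
\xi:=\prod_Ub_{I_U}\ \cdot\ \prod_{\text{events}}(\text{attached element})\ \cdot\ \prod_Ub_{I'_U},
\end{equation}
where $b_{I_U}$ acts on the initial positions of $U$ and $b_{I'_U}$ on its final positions.

Let $F_U$ be the variety of flags in $U$ that agree with the standard flag in the dimensions outside $I_U$ and with the opposite flag in the dimensions outside $I'_U$. Let $L_U$ and $P_U$ be the tautological line and hyperplane on $F_U$, and put $y_U:=c_1(L_U^*)$ and $y'_U:=c_1(U/P_U)$. Both classes vanish if $\dim U=1$, and they coincide if $\dim U=2$.

\begin{lemma}\label{schedule}
If some $F_U$ is empty, then $\theta_x(\xi)=0$. If for every $U$ at least one of $I_U,I'_U$ is the full set, then $\theta_x(\xi)$ is the rank of multiplication by
$$ \prod_{\text{contacts }(U,\tilde U)}(y'_U+y_{\tilde U})\qquad\mbox{on}\qquad\bigotimes_UH^*(F_U,\F), $$
where $U$ is the left member of the contact and $\tilde U$ the right member.
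\end{lemma}
\begin{proof}
We begin with the second statement. Replace each crossing permutation in $\xi$ by $\prod(1+s_i)$, taken along a reduced word, and let $\pi:\BS\to\{\text{flags}\}$ correspond to the resulting product $\tilde\xi$.

Let $Z\subseteq\BS$ consist of the following sequences. The initial steps move to a split flag $(\phi_U)$. Each contact leaves the flag unchanged. Each crossing passes, in the unique possible way, to the split flag with the same $\phi_U$ and the new ordering. The final steps move to any split flag they can reach. Then $Z$ is a product over the blocks. Since one of $I_U,I'_U$ is full, $\pi$ restricts to a submersion from $Z$ onto the product of the flag varieties of the blocks. Its fibre over $E_x$ is $F:=\prod_UF_U$.

Fix a point of $F$. It is fixed by the torus that acts by a scalar on each block, and this torus acts trivially on the tangent space of $Z$. We produce further tangent vectors to $\BS$ from the events.

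Suppose that $U$ crosses $\tilde U$, with $U$ on the left before the event. An element of $1+\Hom(\tilde U,U)$ fixes the flag at the beginning of the event. Applying it to all later flags gives another point of $\BS$. In the final ordering $\tilde U$ precedes $U$, so $d\pi$ maps the resulting copy of $\Hom(\tilde U,U)$ injectively into the tangent space of the Schubert cell of $x$.

Suppose next that $(U,\tilde U)$ is a contact, at the positions $i,i+1$. An element of $1+\Hom(U/P_U,L_{\tilde U})$ moves only the $i$-dimensional subspace of the current flag. Applying it to all flags after the contact again gives a point of $\BS$. Now $U$ precedes $\tilde U$ in the final ordering, so $d\pi$ maps the resulting line injectively into the tangent space of the slice $\mathcal S$.

Different events involve different pairs of blocks, so these subspaces have distinct nonzero weights for the torus. By counting dimensions, they and the tangent space of $Z$ form a direct sum decomposition of the tangent space of $\BS$. Hence the kernel of $d\pi$ is the tangent space of $F$, and $F$ is open and closed in $\pi^{-1}(E_x)$. As that fibre is connected, it equals $F$. The decomposition also shows that the normal bundle of $F$ in $\pi^{-1}(\mathcal S)$ is the direct sum of the line bundles $\Hom(U/P_U,L_{\tilde U})$. Their first Chern classes are $-(y'_U+y_{\tilde U})$. By Lemma \ref{euler}, $\theta_x(\tilde\xi)$ is the stated rank.

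Writing $s_i=(1+s_i)-1$, we see that $\xi-\tilde\xi$ is a signed sum of products in which some letter of a crossing is omitted. The variety of such a product is the subvariety of $\BS$ where the omitted steps do not move the flag. It misses $F$, because on $F$ every step of a crossing moves the flag. So $\theta_x(\xi)=\theta_x(\tilde\xi)$.

For the first statement, embed all the varieties in the one for which every $I_U$ and $I'_U$ is full. Its fibre is the product of the flag varieties of the blocks. The subvarieties meet this fibre only where $\phi_U\in F_U$ for all $U$, that is, nowhere.
\end{proof}

The elements (\ref{xi}) need not have the form $\per(A)$. The next Lemma, a simple case of the path expansion used in [St], tells us how to modify them.

\begin{lemma}\label{forest}
Let $A_1,\dots,A_r$ be $N\times N$ matrices such that $A_t$ agrees with the identity matrix outside $\Omega_t\times\Omega_t$. Suppose that the bipartite graph that joins each $t$ to the elements of $\Omega_t$ is a forest. Then $\per(A_1\cdots A_r)=\per(A_1)\cdots\per(A_r)$.
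\end{lemma}
\begin{proof}
The left hand side is a weighted sum over families of $N$ paths of length $r$ in $\{1,\dots,N\}$. The paths start at distinct points and end at distinct points, and in step $t$ they move only inside $\Omega_t$. For $i\in\Omega_t$, consider the change during step $t$ of the number of paths located at $i$. This is a function on the edges of the forest whose sum around every node is zero, so it vanishes. Thus the paths are at distinct points at all times. Such families give the right hand side.
\end{proof}

\begin{Thm}\label{graph}
Let $\ell\equiv1\bmod 12$ be a prime, and let $N$ be at least seven times the total number of vertices and edges of $\Gamma$. In time polynomial in $N$ and $\ell$ one can compute $x\in S_N$ and a matrix $A$ over $\Fl$ such that $\Imm_x(A)$ is the class of $\rho(\Gamma')$ modulo $\ell$.
\end{Thm}
\begin{proof}
Order the vertices and the edges of $\Gamma$. For each vertex $v$ take a \emph{vertex block} of dimension $k_v+1$. For each edge $e$ take two \emph{edge blocks} $U_e,\tilde U_e$ of dimension $2$, where $U_e$ belongs to the earlier endpoint of $e$ and $\tilde U_e$ to the later one. These blocks correspond to the vertices of $\Gamma'$. We give each vertex block $k_v$ \emph{auxiliary} blocks of dimension $1$, and each edge block one such block. The remaining dimensions are filled by blocks of dimension $1$ at the far left, which take part in no event.

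\medskip
We first describe the schedule. If some blocks stand immediately to the left of a block $U$, we can reverse their order by crossings in such a way that each is next to $U$ at some moment, and let it make contact with $U$ at that moment. We call this a \emph{fan}. Initially, each vertex block is preceded by the edge blocks that belong to it, in decreasing order of the edges, and each block has its auxiliary blocks immediately to its left. We then proceed as follows.
\begin{enumerate}
\item Perform a fan of the auxiliary blocks at each block.
\item Move the auxiliary blocks to the left of all vertex and edge blocks, keeping their order.
\item Perform a fan of the edge blocks at each vertex block.
\item By a shortest sequence of crossings, arrange the blocks so that the pairs $U_e,\tilde U_e$ come in increasing order of $e$, followed by the vertex blocks in their original order.
\item Make the contacts $(U_e,\tilde U_e)$.
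\end{enumerate}
In step 2 an auxiliary block crosses only vertex and edge blocks to its left. In step 4 the only pairs that cross are edge blocks at different vertices, other than the pairs $U_e,\tilde U_e$, and a vertex block with an edge block of a later vertex. So no pair has two events. The contacts in steps 3 and 5 are the edges of $\Gamma'$, and a vertex block is always the right member of its contacts.

\medskip
We now define $\eta\in\Fl S_N$ by modifying (\ref{xi}).
\begin{itemize}
\item For a vertex block of dimension $k+1$, the initial factor is the sum of all permutations of its positions. The final factor is the transposition of its first and last positions. Its $k$ auxiliary contacts carry the elements $1-\omega^m(1+s_i)$ for $m=1,\dots,k$, where $\omega\in\Fl$ is a primitive $(k+1)$'th root of unity.
\item For an edge block, both the initial and the final factor are the transposition of its two positions. Its auxiliary contact carries $1+2(1+s_i)$.
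\end{itemize}
The other contacts and the crossings are unchanged.

We claim that $\eta=\per(A)$ for an explicit $A$. Move all factors that are permutations to the right, so that the other factors act on sets of strands. Each of these is $\per$ of an all-ones block or of a $2\times2$ block, since $\per\left(\begin{smallmatrix}1+c&c\\1&1\end{smallmatrix}\right)=1+c(1+s_1)$. The first strand of a vertex block is joined to its auxiliary strands and to the right strands of its edge blocks. The right strand of $U_e$ is also joined to the left strand of $\tilde U_e$. The left strand of each edge block is joined to its auxiliary strand. Nothing joins the two strands of $\tilde U_e$, and so there is no cycle. Lemma \ref{forest} proves the claim.

\medskip
It remains to compute $\theta_x(\eta)$. Given a finite dimensional $\F[y]$-module for each vertex of $\Gamma'$, consider the rank of $f_{\Gamma'}$ on their tensor product. This rank is additive in each module. We may therefore evaluate it, modulo $\ell$, on formal $\Fl$-linear combinations of the modules $J_m:=\F[y]/(y^m)$. Multiplying $f_{\Gamma'}$ by one of the variables has the same effect as applying the operator $Y:J_m\mapsto J_{m-1}$ at the corresponding vertex, where $J_0=0$. We expand $\eta$ in elements of the form (\ref{xi}), for the schedule with some auxiliary contacts omitted, and apply Lemma \ref{schedule}. Each auxiliary contact that is kept contributes a factor $Y$.

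For an edge block, write each of its two transpositions as $b_{\{1\}}-b_\emptyset$. The variety $F_U$ is a projective line in one of the four terms, a point in two of them, and empty in the last. So the block contributes
$$ (1+2Y)(J_2-2J_1)=J_2. $$

For a vertex block, a permutation that fixes its first position commutes with the contacts and is absorbed by the initial factor. Hence $\eta$ depends on the final factor only through the image of the first position. We may thus replace the final factor by
$$ \frac{1}{k!}\,b_{\{1,\dots,k\}}-\frac{1}{(k-1)!}\,b_{\{1,\dots,k-1\}}. $$
In these two terms $F_U$ is the flag variety of $\C^{k+1}$ and of $\C^k$. Their cohomology is free over $J_{k+1}$ of rank $k!$ and free over $J_k$ of rank $(k-1)!$, respectively. So the block contributes
$$ \prod_{m=1}^k(1-\omega^mY)\,(J_{k+1}-J_k)=(1+Y+\dots+Y^k)(J_{k+1}-J_k)=J_{k+1}. $$
The tensor product of these contributions is $\mathcal A_{\Gamma'}$, and the Theorem follows.
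\end{proof}

\section{Flattenings.}
Let $\tau:\{0,1,2,3\}^m\to\{0,1\}$ be a function, viewed as a tensor over $\F$. For $Q\subseteq\{1,\dots,m\}$, the flattening $\tau_Q$ is the matrix of $\tau$ whose rows are indexed by the coordinates in $Q$ and whose columns are indexed by the other coordinates. We put
$$ R(\tau):=\sum_Q\rank_{\F}\tau_Q. $$
Sums of this kind are dimensions of spaces of partial derivatives, whose complexity was studied in [GKPT].

\begin{Thm}\label{flatten}
Suppose that $\tau$ is given by a Boolean circuit with $d$ gates. In polynomial time one can construct a graph $\Gamma$, with $O((d+m^2)\log p)$ vertices and edges, such that $\rho(\Gamma')=R(\tau)$.
\end{Thm}
\begin{proof}
Our graphs will be bipartite, and we call the two kinds of vertices rows and columns. A row has capacity $1$. A column has degree $2$, $3$ or $4$, and its capacity is one less than its degree. If $\Gamma$ is of this type, then so is $\Gamma'$.

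Write $f:=f_{\Gamma'}$, and let $\int$ denote the coefficient of the top monomial of $\mathcal A_{\Gamma'}$. The pairing $\int gg'$ is nondegenerate, so $\rho(\Gamma')$ is the rank of the form $(g,g')\mapsto\int gg'f$. We regard a monomial $g=\prod y_v^{\iota_v}$ as placing $\iota_v$ \emph{marks} on each vertex $v$. In a term of $f$, call an edge \emph{used} if the variable of its row is chosen. Then $\int gf$ counts, modulo $p$, the sets of used edges such that each row $v$ meets $1-\iota_v$ of them and each column $v$ meets $1+\iota_v$ of them. Without marks, these are the perfect matchings. For every such set of edges and every set $B$ of vertices,
\begin{equation}\label{flux}
\#\{\text{marks in }B\}=\#\{\text{rows in }B\}-\#\{\text{columns in }B\}+c_B-r_B,
\end{equation}
where $c_B$ and $r_B$ are the numbers of used edges that leave $B$ from a column and from a row.

\medskip
\emph{Weights.} An edge from a row $u$ to a column $u'$ can be given any weight $c\in\{1,\dots,p-1\}$, as follows. From the binary expansion of $c$, build an acyclic directed graph with $O(\log p)$ nodes and exactly $c$ paths from its source to its sink, in which every node other than the source has indegree $1$ or $2$. Replace each node by a row and a column joined by an edge. Replace each arc by an edge from the row of its tail to the column of its head. Join $u$ to the column of the source, and $u'$ to the row of the sink. If there are no marks on the new vertices, these two edges are both used or both unused, and the number of ways to match the new vertices is $c$ or $1$ accordingly. The same holds after subdividing.

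\medskip
\emph{Junctions.} We use the matrix from [V],
$$ X=\begin{pmatrix}0&1&-1&-1\\1&-1&1&1\\0&1&1&2\\0&1&3&0\end{pmatrix}. $$
Its permanent is zero. So are the permanents obtained by deleting row and column $1$, or row and column $4$, or both. Deleting row $1$ and column $4$, or row $4$ and column $1$, gives the permanent $4$.

To \emph{couple} two edges $uu'$ and $vv'$, where $u$ and $v$ are rows, we remove them and insert the weighted bipartite graph of $X$ modulo $p$. We join $u$ to its column $1$, $u'$ to its row $4$, $v$ to its column $4$, and $v'$ to its row $1$. All the vertices of $\Gamma'$ that are inserted in this way form a \emph{junction}. It is attached to $u,u',v,v'$ by four outer edges. Suppose that a junction has no marks, and prescribe which outer edges are used. The number of ways to match its interior is $4$ modulo $p$ if exactly the outer edges at $u,u'$, or exactly those at $v,v'$, are used. In all other cases it is $0$ modulo $p$. Thus an unmarked junction behaves like the two original edges, subject to the condition that exactly one of them is used.

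\medskip
\emph{The graph.} Encode the $j$'th argument $a_j$ of $\tau$ by three Boolean variables $z_{j,1},z_{j,2},z_{j,3}$, where $z_{j,i}=1$ if and only if $i>a_j$. Take a circuit of AND and NOT gates that accepts exactly the encodings of those $a$ with $\tau(a)=1$. We rewrite it as a system of constraints, each saying that exactly one entry of a list of literals is true. For an AND gate with input literals $z,z'$, introduce four variables and impose the lists
$$ (q_{00},q_{01},q_{10},q_{11}),\qquad(q_{10},q_{11},\bar z),\qquad(q_{01},q_{11},\bar z'). $$
These determine the new variables, and $q_{11}$ is the output of the gate. The output $o$ of the circuit is forced to be true by the list $(o,\bar o,\bar o)$. An assignment of the $z_{j,i}$ extends to one solution if it is accepted, and to none otherwise.

The graph $\Gamma$ has the following parts.
\begin{enumerate}
\item[a)] For each variable $z$ there is an even cycle. Its two perfect matchings represent the two values of $z$, so that its edges alternately represent the literals $z$ and $\bar z$. We take it long enough for no edge to be coupled twice below.
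\item[b)] For each constraint there is a row and a column, joined by one edge for each literal of the list. This edge is coupled to an edge representing the negated literal.
\item[c)] For each $j$ there is a path $t_0,c_1,t_1,c_2,t_2,c_3,t_3$, where the $t_i$ are rows and the $c_i$ are columns. After deleting $t_a$ it has a unique perfect matching, which uses $c_it_i$ if and only if $i>a$.
\item[d)] For each $j$ and $i$ there is a \emph{chain} of $m+1$ junctions, leading from an edge that represents $\bar z_{j,i}$ to the edge $c_it_i$ of the $j$'th path. Between two consecutive junctions we put a row and a column joined by two parallel edges, and each of the two junctions is coupled to one of these.
\end{enumerate}
When there are no marks on a chain, it forces $c_it_i$ to be used if and only if $z_{j,i}=1$. The size of $\Gamma$ and the degrees of its columns are as required.

\medskip
\emph{The rank.} Let $Z_j$ be the set of vertices of $\Gamma'$ on the $j$'th path and on its three chains, excluding the first junction of each chain. We claim that $\int gf=0$ unless
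\begin{equation}\label{transversal}
g=y_{v_1}\cdots y_{v_m}\qquad\mbox{with } v_j\in Z_j.
\end{equation}
Suppose that $\int gf\ne0$. There are $m$ more rows than columns, so $g$ has $m$ marks by (\ref{flux}). Hence every chain contains an unmarked junction, and we choose one in each chain. Sum first over the interiors of the chosen junctions. Only terms remain in which the two outer edges on either side of each chosen junction are both used or both unused, and some such term exists. Let $B_j\subseteq Z_j$ be the part cut off by the three chosen junctions that lead to the $j$'th path. It has one more row than columns, and in a remaining term $c_{B_j}=r_{B_j}$. By (\ref{flux}), $B_j$ has exactly one mark. This accounts for all $m$ marks and proves the claim.

For $g$ as in (\ref{transversal}), the parts a) and b) and the first junctions are unmarked. Summing over them gives
$$ \int gf=4^{\,e}\sum_{a}\tau(a)\prod_j\varphi_j(v_j,a_j). $$
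Here $e$ is the number of junctions outside the $Z_j$. The number $\varphi_j(v,a_j)$ counts the configurations on $Z_j$ with a mark at $v$ and with the boundary condition given by $a_j$. For the four rows of the $j$'th path we have $\varphi_j(t_a,a')=4^{3m}\delta_{a,a'}$. So the matrix $\varphi_j$ has rank $4$, which is its number of columns.

By the claim, a monomial lies in the radical of the form $\int gg'f$ unless it is $\prod_{j\in Q}y_{v_j}$ for some $Q$ and some $v_j\in Z_j$. The monomials that belong to $Q$ pair only with those that belong to its complement. The corresponding block of the form is
$$ 4^{\,e}\,\Big(\bigotimes_{j\in Q}\varphi_j\Big)\ \tau_Q\ \Big(\bigotimes_{j\notin Q}\varphi_j\Big)^{\rm t}, $$
and it has the same rank as $\tau_Q$. Summing over $Q$ we get $\rho(\Gamma')=R(\tau)$.
\end{proof}

\section{Simples.}
We need one more reduction, from computations to tensors.

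\begin{lemma}\label{machine}
Let $\mathcal L$ be a language in $\PSPACE$. From an input word one can compute in polynomial time an integer $q$ and circuits for two tensors $\tau,\tau'$ with $2q$ arguments, such that for every $p$
$$ R(\tau')-R(\tau)=2^q(2^q-2)+\begin{cases}0&\mbox{if the word belongs to }\mathcal L,\\2&\mbox{otherwise.}\end{cases} $$
\end{lemma}
\begin{proof}
Take a deterministic machine for $\mathcal L$ that runs in polynomial space. We equip it with a clock, and let it erase its tape and wait until the clock reaches a fixed final value. Its configurations are then words $c\in\{0,1\}^q$. There is a partially defined successor function $\sigma$, computed by a circuit of polynomial size, that advances the clock by one. There is an initial configuration $c_0$, where $\sigma$ is defined, and an accepting configuration $c_1$, where it is not. The word belongs to $\mathcal L$ if and only if iterating $\sigma$ leads from $c_0$ to $c_1$.

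Let $\hat c$ be equal to $c$ if its clock is even, and be obtained by adding $2$ to every letter of $c$ if its clock is odd. Then $\hat c$ and $\widehat{\sigma c}$ differ in every coordinate. Let $\tau$ take the value $1$ at $(c,\hat c)$ and at $(c,\widehat{\sigma c})$ whenever $\sigma c$ is defined, and also at $(c_1,\hat c_1)$. Let it be $0$ elsewhere. Let $\tau'$ be obtained from $\tau$ by adding the value $1$ at $(22\cdots2,\hat c_0)$. We compare the flattenings, writing $Q_0:=\{1,\dots,q\}$.

Suppose that both $Q$ and its complement meet $Q_0$. Then the new entry lies in a zero row and in a zero column of $\tau_Q$, and the rank increases by one. There are $2^q(2^q-2)$ such sets $Q$.

Suppose that $Q$ strictly contains $Q_0$. The new entry turns a zero row into a unit vector. The row of $\tau_Q$ through the entry $(c_0,\hat c_0)$ is this same unit vector, because the entry $(c_0,\widehat{\sigma c_0})$ lies in another row. So the rank does not change.

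Suppose that $Q=Q_0$, and let $e_c$ be the unit vector at the column $\hat c$. The nonzero rows of $\tau_Q$ are $e_{c_1}$ and the vectors $e_c+e_{\sigma c}$, and the new row is $e_{c_0}$. If $c_0$ leads to $c_1$, then $e_{c_0}$ is an alternating sum of old rows. Otherwise $c_0$ leads to a terminal configuration $c_2\ne c_1$. Consider the linear form that sends $e_c$ to $(-1)^{{\rm clock}(c)}$ if $c$ leads to $c_2$, and to $0$ if not. It vanishes on the old rows and not on $e_{c_0}$. So the rank increases by one exactly when the word is not in $\mathcal L$.

The sets $Q$ disjoint from $Q_0$ give the transposes of the last two cases.
\end{proof}

In our main result the partition $\lambda$ is given by its Young diagram, that is, in unary.

\begin{Thm}\label{main}
a) The function $(p,\lambda)\mapsto\dim D(\lambda)$ can be computed in polynomial space.

b) Let $\varepsilon>0$. Every language in $\PSPACE$ can be decided in polynomial time from two values of this function. These can be taken at partitions of size at most $p^{1+\varepsilon}$ with at most $p^{\varepsilon}$ parts.

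c) If this function belongs to $\GapP$, even if only on the partitions in b), then ${\sf P}^{\SP}=\PSPACE$.
\end{Thm}
\begin{proof}
For a), recall from [J] that $\dim D(\lambda)$ is the rank modulo $p$ of the Gram matrix of the standard polytabloids. This holds for $p=2$ as well. The matrix has at most $n!$ rows, and each entry can be computed in polynomial space. By [Mu] the rank of a matrix over any field is computed by uniform circuits of polylogarithmic depth, and hence by [Bo] in space polylogarithmic in the size of the matrix. Recomputing the entries whenever they are needed, we obtain a).

For b), consider an input word of length $d$, and let $\tau,\tau'$ be as in Lemma \ref{machine}. There is a constant $c$ such that, for every odd prime $p$, the two graphs of Theorem \ref{flatten} have $O(d^c\log p)$ vertices and edges. Fix an integer $a\ge\max(16,5/\varepsilon)$ and put $N:=d^{c+1}$. Choose primes $p$ and $\ell$ with
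$$ N^a\le p\le 2N^a,\qquad N^2<\ell<2N^2,\qquad \ell\equiv1\bmod12. $$
For large $d$ these exist by the prime number theorem for arithmetic progressions, and they are found by direct search. For large $d$ the hypotheses of Theorems \ref{extract} and \ref{graph} are also satisfied. The finitely many remaining words are decided from a table.

Apply Theorem \ref{flatten} to $\tau$, then Theorem \ref{graph}, and then Theorem \ref{extract}. In polynomial time we obtain a partition $\lambda$ and a rational number $C$ with
$$ \dim D(\lambda)/C\equiv R(\tau)\mod\ell. $$
The size of $\lambda$ is at most $pN^2\le p^{1+\varepsilon}$, and it has at most $N^5\le p^{\varepsilon}$ parts. In the same way we obtain $\lambda'$ and $C'$ from $\tau'$. Since $\ell$ is odd, Lemma \ref{machine} shows that the word belongs to the language if and only if
$$ \frac{\dim D(\lambda')}{C'}-\frac{\dim D(\lambda)}{C}\equiv2^q(2^q-2)\mod\ell. $$
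This proves b).

Finally, a value of a function in $\GapP$ is the difference of two values of functions in $\SP$. Under the hypothesis of c), part b) therefore gives $\PSPACE\subseteq{\sf P}^{\SP}$. The other inclusion always holds.
\end{proof}

\noindent
{\bf Remark}. The construction of [RH], like the usual Gram matrix, presents $\dim D(\lambda)$ as the rank of a matrix of exponential size. Theorem \ref{main} shows that this is the true nature of the problem: the dimension is as hard as any rank of an exponentially large matrix with easily computed entries.

\medskip
\noindent
{\bf Remark}. For $\varepsilon<1$ our examples have $n<p^2$. The Sylow $p$-subgroups of $S_n$ are then abelian, and this is the range for which the conjecture of James was formulated. By part c), no corrected version of that conjecture can give the dimensions as signed counts in this range, unless ${\sf P}^{\SP}=\PSPACE$.

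\medskip
\noindent
{\bf Remark}. We have used that $p$ grows with the input in two places. It exceeds the number of rows in Lemma \ref{dimension}, and it leaves room for the set $\Sigma$ in Theorem \ref{extract}. We leave open whether $\dim D(\lambda)$ is $\PSPACE$-complete for a fixed prime.

\end{document}
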